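\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{prob}{Problem}
\newtheorem{thma}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}{Claim}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{rem}{Remark}[section]
\newtheorem{ex}{Example}[section]

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\pa}{\partial}
\newcommand{\te}{\theta}
\newcommand{\om}{\omega}
\newcommand{\g}{\gamma}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Sep}{Sep}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title{Dicritical foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a singular holomorphic foliation, of arbitrary dimension and codimension, is dicritical if and only if the leaves that reach the singular set along an analytic curve form a non-pluripolar set. For foliations by curves this answers a question of Rebelo and Reis, and shows that dicriticalness is a topological invariant in every dimension.
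\end{abstract}

\maketitle

\tableofcontents

\section{Definitions and statement of the results}\label{s:1}

A separatrix of a germ of foliation by curves at $0\in\C^n$ is a germ of irreducible invariant curve through $0$ that is not contained in the singular set. When $n=2$ a separatrix always exists \cite{CS}, and Seidenberg's reduction of singularities \cite{Se} gives a well known alternative:

\begin{thma}\label{t:11}
A germ of foliation at $0\in\C^2$ either has finitely many separatrices, or has separatrices filling a set with non-empty interior. The second case occurs exactly when some sequence of blow-ups produces a non-invariant exceptional component.
\end{thma}

In the second case the foliation is called dicritical. Our aim is to relate non-invariant exceptional components to the size of the set of separatrices in any dimension. For $n\ge3$ this set is much more complicated. It may be empty \cite{GL}, and further possibilities appear in examples \ref{ex:11} and \ref{ex:12}.

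Let $M$ be a connected complex manifold of dimension $n$ and $\F$ a singular holomorphic foliation on $M$ of dimension $p$ and codimension $q=n-p$, where $1\le p<n$. Locally $\F$ is given by a holomorphic $q$-form $\om$ whose zero set $\Sing(\F)$ has codimension $\ge2$, and which is locally decomposable and integrable outside this set. By a leaf we mean a leaf of $\F|_{M\setminus\Sing(\F)}$. We fix an analytic subset $Z$ of $M$ contained in $\Sing(\F)$, for instance a singular point.

\begin{definition}\label{d:1}
A {\it tangent arc issued from $Z$} is a germ of holomorphic map $\g\colon(\C,0)\to M$ such that
\begin{equation}\label{eq:1}
\g(0)\in Z\,,\qquad \om(\g(t))\not\equiv0\,,\qquad i_{\g'(t)}\,\om(\g(t))\equiv0\,.
\end{equation}
The point $\g(0)$ is its {\it center}. For small $t\ne0$ the points $\g(t)$ belong to a single leaf. The union of all the leaves obtained in this way is denoted by $\Sep(\F,Z)$.
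\end{definition}

When $p=1$ the tangent arcs are the parametrizations of the separatrices.

\begin{definition}\label{d:2}
Let $U\subset M$ be open, let $\sigma\colon U_k\to\dots\to U_0=U$ be a finite sequence of blow-ups, and let $\F_j$ be the transform of $\F$ on $U_j$. We call $\sigma$ {\it admissible} if each center $C_j\subset U_j$ is smooth, is contained in $\Sing(\F_j)$ and lies over $Z$. The foliation $\F$ is {\it dicritical along $Z$} if, for some admissible $\sigma$, the exceptional divisor has an irreducible component that is not $\F_k$-invariant.
\end{definition}

It is easy to see that $\Sep(\F,Z)$ has interior points if $\F$ is dicritical along $Z$. For foliations by curves, Rebelo and Reis \cite[\S2.1]{RR} point out that the converse holds for $n\le3$, thanks to the resolution theorems available in these dimensions (cf. \cite{Se}, \cite{Pa}, \cite{MP}). They consider it likely to be true in general, and note that no proof avoiding resolution is known. We prove it for all $n$ and $p$, and under a much weaker hypothesis.

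A set is {\it pluripolar} if it is locally contained in the $-\infty$ locus of a plurisubharmonic function $\not\equiv-\infty$. Such sets have Lebesgue measure zero, and a countable union of them is pluripolar (cf. \cite{Kl}).

\begin{thm}\label{t:1}
Let $\F$ be a singular holomorphic foliation on $M$, of any dimension, and $Z\subset\Sing(\F)$ an analytic subset. The following conditions are equivalent:
\begin{itemize}
\item[(a).] $\F$ is dicritical along $Z$.
\item[(b).] $\Sep(\F,Z)$ has non-empty interior.
\item[(c).] $\Sep(\F,Z)$ is not pluripolar.
\end{itemize}
\end{thm}

\begin{rem}
The singularities of $\F$ are arbitrary, and no reduction of singularities of foliations is used. If $Z$ is smooth, the sequence in (a) can be chosen to begin with the blow-up of $Z$, as is required in \cite{RR}. Among the earlier results valid in all dimensions, let us mention the reduction of absolutely isolated singularities of vector fields \cite{CCS}, and the study of dicriticalness in codimension one in \cite{Ca} and \cite{CM}.
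\end{rem}

\begin{ex}\label{ex:11}
In the non-dicritical case $\Sep(\F,Z)$ need not lie in a proper analytic subset. Let $\F$ be defined on $\C^3$ by $x\,\pa_x+zy\,\pa_y$ and let $Z=(x=y=0)$. Outside $(xy=0)$, the set $\Sep(\F,Z)$ is the union of the planes $(z=c)$ with $c$ a positive rational number.
\end{ex}

\begin{ex}\label{ex:12}
Consider at $0\in\C^3$ the vector field
\[
x^2\,\pa_x+xy\,\pa_y+\Big(z-\frac{xy}{1+y^2}\Big)\pa_z\,.
\]
Each plane $(y=cx)$ contains the formal separatrix $z=\sum_{j\ge1}j!\,s_j(c)\,x^{j+1}$, where $s_j$ is the Taylor polynomial of order $j$ of the sine function. This series converges if and only if $c\in\pi\mathbb{Z}$. The only other separatrix through $0$ is the $z$-axis. Thus the number of separatrices is countably infinite, which never happens for $n=2$.
\end{ex}

Example \ref{ex:12} shows that convergence is a transcendental condition on the parameters of a family of formal separatrices. For this reason we will work with formal objects.

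\begin{definition}\label{d:3}
A {\it formal tangent arc} is a series $\g\in\C[[t]]^n$, in a chart of $M$, that satisfies (\ref{eq:1}). A {\it tangent family} is a series
\[
\Phi(b,t)=\sum_{j\ge0}\Phi_j(b)\,t^j\in\OO(\Delta)[[t]]^n\,,
\]
where $\Delta$ is a polydisc (possibly a point), such that every {\it member} $\Phi(b,\cdot)$, $b\in\Delta$, is a formal tangent arc. The {\it rank} of $\Phi$ is the rank of its Jacobian matrix with respect to $(b,t)$, over the fraction field of $\OO(\Delta)[[t]]$.
\end{definition}

Theorem \ref{t:1} will follow from the next two results. In the first one nothing is assumed about the growth of the $\Phi_j$.

\begin{thm}\label{t:2}
If there is a tangent family $\Phi$ of rank $n$, then $\F$ is dicritical along $Z$. More precisely, after an admissible sequence of blow-ups, the members $\Phi(b,\cdot)$ with $b$ in some non-empty open set lift to arcs centered at regular points. If $p=1$, these members are formal parametrizations of convergent separatrices.
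\end{thm}

\begin{thm}\label{t:3}
If all tangent families have rank $<n$, then $\Sep(\F,Z)$ is pluripolar.
\end{thm}

Let us state two consequences. For $n=2$ the first one is classical (cf. \cite{CLS}).

\begin{Cor}\label{c:1}
Let $\F$ and $\F'$ be germs of foliations at $0\in\C^n$, both singular at $0$. Assume one of the following:
\begin{itemize}
\item[(a).] They have dimension one, and there is a germ of homeomorphism of $(\C^n,0)$ sending $\Sing(\F)$ onto $\Sing(\F')$ and leaves onto leaves.
\item[(b).] They have any dimension and are formally equivalent.
\end{itemize}
Then $\F$ is dicritical along $\{0\}$ if and only if $\F'$ is.
\end{Cor}

The second concerns a polynomial system $dz/d\tau=X(\tau,z)$, $z\in\C^n$. We say that a solution has an {\it algebraic pole} if one of its analytic continuations is given, near some $\tau_0\in\C$, by an unbounded meromorphic function of $(\tau-\tau_0)^{1/e}$, where $e\ge1$. By a {\it principal balance} we mean a family of unbounded solutions
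\[
\tau=\tau_0(b)+t^e\,,\qquad z=t^{-\ell}\,\zeta(b,t)\,,
\]
where $b$ varies in a polydisc of $\C^n$, $\tau_0$ and $\zeta$ are holomorphic for small $|t|$, and $(b,t)\mapsto(\tau,z)$ is a local biholomorphism for $t\ne0$. These are the series sought in the (weak) Kowalevski--Painlev\'e test. Their existence for algebraically completely integrable systems was proved in \cite{AvM}. No integrability is assumed below.

\begin{Cor}\label{c:2}
If a polynomial system has no principal balance, then the initial conditions $(\tau,z)\in\C^{n+1}$ of the solutions having an algebraic pole form a pluripolar set.
\end{Cor}

When $p\ge2$ a topological equivalence need not preserve the analytic curves inside the leaves, and our argument leaves the following question unanswered:

\begin{prob}
Does part (a) of corollary \ref{c:1} extend to foliations of dimension $p\ge2$?
\end{prob}

\begin{rem}
The proofs adapt some classical ideas. Lemma \ref{l:22} is a version with parameters of two known facts about power series solutions of differential equations: they are determined by a finite jet (cf. \cite{DL}), and they have Gevrey growth (\cite{Mai}, \cite{Mal}). In \S\ref{s:3} we blow up successive centers, as in Zariski's method for reaching a divisorial valuation (cf. \cite[Lemma 2.45]{KM}). The proof of pluripolarity by means of polynomials that are very small on a Gevrey set is close to the method of \cite{CLP}.
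\end{rem}

\section{Families of formal arcs}\label{s:2}

In this section we show that, after a displacement along the leaves, all tangent arcs belong to countably many tangent families of controlled growth.

\subsection{Gevrey series}\label{ss:21}
Let $K$ be a compact subset of a polydisc $\Delta$. For $f=\sum f_j\,t^j\in\OO(\Delta)[[t]]$, $N\ge0$ and $\rho>0$ set
\[
\|f\|_{N,\rho}=\sum_{j\le N}\rho^j\,\sup_K|f_j|\,.
\]
For vectors and matrices we take the maximum over the entries. On scalar series this seminorm is submultiplicative. The operator $\te=t\,\pa/\pa t$ satisfies $\|\te f\|_{N,\rho}\le N\|f\|_{N,\rho}$.

We say that $f$ is {\it Gevrey} if for every $K$ there is $s>0$ such that $\|f\|_{N,N^{-s}}$ is bounded for $N\ge2$. Equivalently, for every $K$ there are $C$ and $s$ with $\sup_K|f_j|\le C\,(j+1)^{sj}$ for all $j$.

\begin{rem}\label{r:21}
We will use the following facts.
\begin{itemize}
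\item[(a).] The Gevrey series form a subring $\G$ of $\OO(\Delta)[[t]]$. By the second form of the definition and Cauchy's inequalities, $\G$ is stable under $\pa/\pa b_i$, $\pa/\pa t$ and $f\mapsto(f-f_0)/t$.
\item[(b).] If $f\in\G$, then $\|f-f_0\|_{N,N^{-s}}\to0$ as $s\to\infty$, uniformly in $N\ge2$. Summing a geometric series, we see that $1/f\in\G$ if $f_0$ has no zeros.
\item[(c).] Let $\Phi\in\G^n$ and suppose that $\Phi_0(\Delta)$ lies in an open set $Q\subset\C^n$. Given $K$, there is $C$ such that
\[
\|h\circ\Phi\|_{N,N^{-s}}\le C\,\sup_Q|h|
\]
for all large $s$, all $N\ge2$ and all $h\in\OO(Q)$. This follows from (b) and from Cauchy's inequalities for the Taylor series of $h$ at the points of $\Phi_0(K)$.
\end{itemize}
\end{rem}

\subsection{Normalized arcs}\label{ss:22}
Fix a chart of $M$, identified with the unit polydisc $Q\subset\C^n$, on which $\F$ is defined by a $q$-form $\om$. Divide the coordinates into two groups $(x,y)\in\C^p\times\C^q$; there are finitely many ways of doing so. Let $g$ be the coefficient of $dy_1\wedge\dots\wedge dy_q$ in $\om$, and assume $g\not\equiv0$. Since $\om$ is decomposable, we have
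\[
g^{q-1}\,\om=\bigwedge_{i=1}^q\Big(g\,dy_i-\sum_jA_{ij}\,dx_j\Big)\,,
\]
where the $A_{ij}$ are, up to sign, coefficients of $\om$. Hence, for a formal arc $\g=(x,y)$ with $g\circ\g\ne0$, the last condition in (\ref{eq:1}) reads
\begin{equation}\label{eq:2}
\mathcal{E}(x,y):=g(x,y)\,\te y-A(x,y)\,\te x=0\,.
\end{equation}

A formal tangent arc $\g$ centered in $Q$ will be called {\it normalized} if, for some division of the coordinates, $g\circ\g\ne0$ and $x(t)$ is a polynomial.

\begin{lemma}\label{l:21}
Let $\g$ be a convergent tangent arc centered in $Q$ and $\mathcal{L}$ its leaf. There is a holomorphic map $(v,t)\mapsto\g_v(t)\in Q$, defined for $v\in\C^p$, $|v|<1$, and $|t|<\epsilon$, such that:
\begin{itemize}
\item[(a).] Each $\g_v$ is a normalized tangent arc.
\item[(b).] For each $t\ne0$, the points $\g_v(t)$ fill an open subset of $\mathcal{L}$.
\end{itemize}
\end{lemma}

\begin{proof}
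Divide the coordinates so that $g\circ\g\ne0$, write $\g=(x,y)$ and let $k=\ord(g\circ\g)$. Let $a(t)$ be the Taylor polynomial of order $2k+1$ of $x(t)$, and set
\[
h=a(t)+t^{2k+2}\,v-x(t)=O(|t|^{2k+2})\,.
\]
For small $t\ne0$ we have $|g|\ge c\,|t|^k$, with $c>0$, on the ball of center $\g(t)$ and radius $|t|^{k+1}$. Fix $(v,t)$ and consider on this ball the vector field with components $(h,\,g^{-1}A\,h)$. It is tangent to $\F$ and its size is $O(|t|^{k+2})$. Hence its trajectory through $\g(t)$ stays in the ball up to time one. Let $\g_v(t)\in\mathcal{L}$ be the end point.

This point depends holomorphically on $(v,t)$ for $t\ne0$, and it tends to $\g(0)$ when $t\to0$. So the map extends holomorphically to $t=0$. We have $g(\g_v(t))\ne0$ for $t\ne0$, and the $x$-component of $\g_v$ is $a(t)+t^{2k+2}v$.

A leaf meets a flow box in countably many plaques, so that a continuous map with values in $\mathcal{L}$ takes its values locally in one plaque. Therefore $\g_v$ is tangent to $\F$, which gives (a). For $t\ne0$ the map $v\mapsto\g_v(t)$ is an immersion, which gives (b).
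\end{proof}

\subsection{Parametrization of the normalized arcs}\label{ss:23}

\begin{lemma}\label{l:22}
There are countably many Gevrey tangent families, centered in $Q$, such that every normalized formal tangent arc is a member of one of them.
\end{lemma}

We first treat the linearized equation. We use the ring of operators $\C[[t]][\te]$, where $\te\,t=t\,(\te+1)$. In this ring the multiples of a power of $t$ form a two-sided ideal.

\begin{claim}\label{cl:21}
Let $\Lambda=f\,\te+B$, where $0\ne f\in\C[[t]]$ and $B$ is a $q\times q$ matrix over $\C[[t]]$. There are $r\ge0$, a monic polynomial $\chi$ and a $q\times q$ matrix $R$ over $\C[t,\te]$, of degree $\le r$ in $t$, such that
\begin{equation}\label{eq:3}
R\,\Lambda\equiv t^r\,\chi(\te)\,I\pmod{t^{r+1}}\,.
\end{equation}
\end{claim}

\begin{proof}
Set $\mathcal{D}=\C((t))[\te]$ and let $e_1,\dots,e_q$ be the standard basis of the left module of row vectors $\mathcal{D}^q$. The quotient $\mathcal{D}^q/\mathcal{D}^q\Lambda$ is spanned over $\C((t))$ by the classes of the $e_i$. Hence the classes of $e_i,\te e_i,\dots,\te^qe_i$ are linearly dependent. This gives a row $R_i$ and an operator $0\ne S_i\in\mathcal{D}$ with $R_i\,\Lambda=S_i\,e_i$.

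After multiplying these relations on the left by constants and powers of $t$, we may assume that all the $R_i$ have entries in $\C[[t]][\te]$ and that $S_i\equiv t^r\chi_i(\te)$ modulo $t^{r+1}$, with $\chi_i$ monic and $r$ independent of $i$. Now multiply $R_i$ on the left by $\prod_{l\ne i}\chi_l(\te-r)$ and discard the multiples of $t^{r+1}$. The resulting rows form a matrix $R$ satisfying (\ref{eq:3}) with $\chi=\chi_1\cdots\chi_q$.
\end{proof}

\begin{proof}[Proof of lemma \ref{l:22}]
Fix a division of the coordinates and non-negative integers $d,r,\mu,\nu,m$, with $m>r$. There are countably many choices.

Let $x(t)$ and $\eta(t)$ be vector polynomials of degrees $\le d$ and $\le m$, with $(x(0),\eta(0))\in Q$. The linearization of $\mathcal{E}$ with respect to $y$ at $(x,\eta)$ is an operator $\Lambda_{x,\eta}=g(x,\eta)\,\te+B$. Consider the set $T$ of all $b=(x,\eta,R,\chi)$ such that:
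\begin{itemize}
\item[(i).] $R$ has degree $\le r$ in $t$ and $\le\nu$ in $\te$, and $\chi$ is monic of degree $\mu$.
\item[(ii).] The congruence (\ref{eq:3}) holds for $\Lambda=\Lambda_{x,\eta}$.
\item[(iii).] $\chi(j)\ne0$ for every integer $j>m$.
\end{itemize}
Condition (ii) is analytic. Since $\chi$ is monic, condition (iii) is open and $\inf_{j>m}|\chi(j)|$ is locally bounded below on $T$ by a positive constant. In particular, $T$ is a locally closed analytic subset of a finite dimensional affine space. By stratifying it, we cover it with countably many embedded polydiscs $\Delta$.

Let $\g=(x,y)$ be a normalized formal tangent arc. Apply claim \ref{cl:21} to the linearization of $\mathcal{E}$ at $\g$. Choose $m$ greater than $r$ and than the integer roots of $\chi$, and write
\[
y=\eta+t^m\,w\,,\qquad \deg\eta\le m\,,\qquad w\in t\,\C[[t]]^q\,.
\]
The linearizations at $\g$ and at $(x,\eta)$ agree modulo $t^{r+1}$. Hence $b=(x,\eta,R,\chi)$ belongs to one of our polydiscs $\Delta$. Let us see that $w$ is determined by $b$.

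By Taylor's formula,
\[
\mathcal{E}(x,\eta+t^mw)=\mathcal{E}(x,\eta)+\Lambda_{x,\eta}(t^mw)+t^{2m}\,(H_0+H_1\,\te w)\,,
\]
where $H_0$ and $H_1$ are holomorphic functions of $(b,t,w)$ near $\Delta\times\{0\}\times\C^q$. We apply $R$ to equation (\ref{eq:2}), divide by $t^{r+m}$ and keep the positive powers of $t$. Using (\ref{eq:3}) and $m>r$, we get
\begin{equation}\label{eq:4}
\chi(\te+m)\,w=t\,\big(f+D_1w+D_2(H_0+H_1\,\te w)\big)\,.
\end{equation}
Here $D_1$ and $D_2$ are matrix polynomials in $\te$ of degrees $\le\nu+1$ and $\le\nu$. Their coefficients, as well as $f$, are holomorphic in $(b,t)$ near $\Delta\times\{0\}$ and do not depend on $w$.

The coefficient of $t^j$ in (\ref{eq:4}) expresses $\chi(j+m)\,w_j$ in terms of $b$ and $w_1,\dots,w_{j-1}$. By (iii), for every $b\in\Delta$ equation (\ref{eq:4}) has a unique solution $w(b,\cdot)\in t\,\C[[t]]^q$, and its coefficients are holomorphic in $b$.

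We assert that $w(b,t)$ is Gevrey. Fix a compact set $K\subset\Delta$. By (\ref{eq:4}) there are $C,\rho_0>0$ such that, for $\rho\le\rho_0$ and $1\le j\le N$,
\[
\|w\|_{j-1,\rho}\le1\quad\Longrightarrow\quad\|w\|_{j,\rho}\le C\,\rho\,N^{\nu+1}\,.
\]
Choose $s$ so that $\rho=N^{-s}$ satisfies $\rho\le\rho_0$ and $C\rho N^{\nu+1}\le1$ for all $N\ge2$. Induction on $j$ gives $\|w\|_{N,N^{-s}}\le1$, as asserted.

Thus $\Phi(b,t)=(x,\,\eta+t^mw(b,t))$ is a Gevrey series on $\Delta$, and $\g$ is one of its members. It remains to discard the members that are not tangent arcs. The conditions
\[
\Phi_0(b)\in Z\,,\qquad\mathcal{E}(\Phi(b,\cdot))=0\,,\qquad g\circ\Phi(b,\cdot)\ne0
\]
define a locally closed analytic subset of $\Delta$. We cover it with countably many embedded polydiscs and restrict $\Phi$ to them.
\end{proof}

\section{Proof of theorem \ref{t:2}}\label{s:3}

We need the embedded resolution of analytic sets in the following form (cf. \cite{Hi}, \cite{BM}):

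\begin{thma}\label{t:31}
Let $W$ be a reduced analytic subset of pure dimension of a complex manifold. Over any relatively compact open set there is a finite sequence of blow-ups after which the strict transform of $W$ is smooth. The centers are smooth, are contained in the successive strict transforms of $W$, and lie over the singular locus of $W$.
\end{thma}

The idea is to blow up an analytic set containing the centers of the arcs for as long as these centers are singular points. The order of a Jacobian determinant will force the process to stop.

\subsection{Lifting a family of rank $n$}\label{ss:31}
Let $\Phi\in\OO(\Delta)[[t]]^n$ have rank $n$. We can shrink $\Delta$ freely, because restriction to a smaller polydisc is injective and preserves the order in $t$. Fix $n$ of the variables $(b,t)$ such that the corresponding Jacobian determinant $J(\Phi)$ is not zero.

\begin{rem}\label{r:31}
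If $h\not\equiv0$ is holomorphic on a connected neighborhood of $\Phi_0(\Delta)$, then $h\circ\Phi\ne0$. Otherwise the chain rule and the rank condition would give $(\pa h/\pa z_i)\circ\Phi=0$ for all $i$. By induction all the derivatives of $h$ would vanish on $\Phi_0(\Delta)$.
\end{rem}

Let $\pi$ be a blow-up whose center $C$ is smooth of codimension $\ge2$. We assert that, after shrinking $\Delta$, the series $\Phi$ has a lift $\widetilde\Phi$ of rank $n$ and that
\begin{equation}\label{eq:5}
\ord J(\widetilde\Phi)\le\ord J(\Phi)\,,\quad\text{with strict inequality if }\Phi_0(\Delta)\subset C\,.
\end{equation}
If $\Phi_0(\Delta)\not\subset C$, it is enough to shrink $\Delta$ so that $\Phi_0(\Delta)$ avoids $C$. Otherwise, take coordinates in which $C=(z_1=\dots=z_c=0)$. We may assume that $z_1\circ\Phi=t^\ell u$ has the least order $\ell\ge1$ among $z_1\circ\Phi,\dots,z_c\circ\Phi$, and that $u(b,0)$ has no zeros on $\Delta$. Then the quotients $(z_i\circ\Phi)/(z_1\circ\Phi)$, $i\le c$, belong to $\OO(\Delta)[[t]]$ and define the lift in a standard chart. The chain rule gives $J(\Phi)=(t^\ell u)^{c-1}J(\widetilde\Phi)$, which proves (\ref{eq:5}).

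Tangency is also preserved. Indeed, $\pi^*\om=h\,\widetilde\om$, where $\widetilde\om$ defines the transformed foliation and $h\not\equiv0$. By remark \ref{r:31}, the identity $i_{\pa\Phi/\pa t}\,\om(\Phi)=0$ implies the same identity for $\widetilde\Phi$ and $\widetilde\om$.

\subsection{End of the proof}\label{ss:32}
Let $\Phi$ be a tangent family of rank $n$. Suppose that we have an admissible sequence $\sigma\colon U_k\to U$ and, after shrinking $\Delta$, a lift $\Psi$ of $\Phi$ to $U_k$. We start with the empty sequence or, if we wish and $Z$ is smooth, with the blow-up of $Z$.

Assume that $\Psi_0(\Delta)\subset\Sing(\F_k)$. Since $\Delta$ is connected, there are irreducible analytic subsets of $\Sing(\F_k)\cap\sigma^{-1}(Z)$ containing $\Psi_0(\Delta)$. Let $W$ be one of minimal dimension. By minimality, $\Psi_0(b_0)$ is a smooth point of $W$ for some $b_0\in\Delta$. Replace $U$ by a relatively compact neighborhood of $\sigma(\Psi_0(b_0))$, and $\Delta$ by a small neighborhood of $b_0$. Since $\sigma$ is proper, we can apply theorem \ref{t:31} to $W$ over the new $U$.

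Each strict transform of $W$ has a dense subset near which the new blow-ups are isomorphisms. It is therefore contained in the singular set of the corresponding foliation. Hence all these blow-ups are admissible, and so is the blow-up of the last, smooth, strict transform of $W$, which we also perform. This last center contains the centers of the lifted arcs. By (\ref{eq:5}), the order of $J$ has decreased.

The order of $J$ is a non-negative integer. So, after finitely many repetitions, we reach a situation in which $\Psi_0(\Delta)\not\subset\Sing(\F_k)$. Shrinking $\Delta$, we may assume that $\Psi_0(\Delta)$ lies in a flow box of $\F_k$ with plaques $y=\text{constant}$. Tangency means that $y\circ\Psi$ does not depend on $t$. When $p=1$ each $\Psi(b,\cdot)$ is thus a formal parametrization of a plaque, and the image of this plaque by $\sigma$ is a convergent separatrix.

Let $D$ be the exceptional divisor of $\sigma$. Outside $D$ the map $\sigma$ is a local isomorphism. The points of $\Psi_0(\Delta)$ are regular and are mapped into $Z\subset\Sing(\F)$, so that $\Psi_0(\Delta)\subset D$. If all the components of $D$ were invariant, $D$ would have an equation of the form $h(y)=0$ in the flow box. We would get $h\circ\Psi=h\circ\Psi_0=0$, contradicting remark \ref{r:31}. Therefore $\F$ is dicritical along $Z$.
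\qed

\section{Proof of theorem \ref{t:3}}\label{s:4}

Throughout this section all tangent families have rank $<n$. We work in the chart $Q$ of \S\ref{ss:22}. We will construct polynomials that vanish approximately, to an order much higher than their degree, along the members of a family. Such polynomials are very small on the members that converge.

\subsection{Approximate vanishing}\label{ss:41}

\begin{lemma}\label{l:41}
Let $\Phi$ be a Gevrey tangent family on $\Delta$, centered in $Q$. There is a proper analytic subset $\Sigma\subset\Delta$ such that every point of $\Delta\setminus\Sigma$ has a neighborhood $V$ and a constant $a>0$ with the following property. For all integers $N\ge2$ and $L\ge1$ there is a subspace $E_{N,L}\subset\OO(Q)$, of codimension at most $(N+1)(L+1)^{n-2}$, such that
\begin{equation}\label{eq:6}
|(h\circ\Phi)_j(b)|\le2^{-L}\,N^{aN}\,\sup_Q|h|\qquad\text{for }h\in E_{N,L}\,,\ b\in V\,,\ j\le N\,.
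\end{equation}
\end{lemma}

\begin{proof}
{\it $1^{st}$ step: the kernel of $d\Phi$.} Let $k=\dim\Delta$ and $\kappa=k+1-\operatorname{rank}(\Phi)$. By hypothesis $k-\kappa\le n-2$.

Every non-zero element of $\G$ is a power of $t$ times an element outside the prime ideal $(t)$. Hence the localization $\G_{(t)}$ is a discrete valuation ring. The vector fields $\xi$ in the variables $(b,t)$, with coefficients in $\G_{(t)}$, such that $\xi(\Phi)=0$ form a saturated submodule of $\G_{(t)}^{k+1}$. This submodule is thus a direct summand, of rank $\kappa$. Clearing denominators, we get Gevrey vector fields $\xi_1,\dots,\xi_\kappa$ that annihilate $\Phi$ and are linearly independent at the general point of $\Delta\times\{0\}$.

These fields are tangent to $(t=0)$. In fact, by (\ref{eq:1}) some coefficient $g$ of $\om$ satisfies $g\circ\Phi=t^\ell u$, with $\ell\ge1$ and $u(b,0)\not\equiv0$. From $\xi_i(g\circ\Phi)=0$ we get $\ell\,u\,\xi_i(t)=-t\,\xi_i(u)$, so that $t$ divides $\xi_i(t)$.

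After renumbering the $b_l$, the determinant of $(\xi_i(b_l))_{i,l\le\kappa}$ is therefore not identically zero on $(t=0)$. Let $\Sigma$ be its zero set in $\Delta$, with $\Sigma=\emptyset$ if $\kappa=0$. Take a point outside $\Sigma$ as the origin of the coordinates $b$. By remark \ref{r:21} we may assume that, near a closed polydisc $K=\{|b|\le\delta\}$,
\[
\xi_i=\frac{\pa}{\pa b_i}+\sum_{l>\kappa}c_{il}\,\frac{\pa}{\pa b_l}+c_{i0}\,t\,\frac{\pa}{\pa t}\,,\qquad1\le i\le\kappa\,,
\]
where the $c_{il}$ are Gevrey. We write $b=(b',b'')\in\C^\kappa\times\C^{k-\kappa}$.

\vskip.1in

{\it $2^{nd}$ step: retraction onto $(b'=0)$.} Let $h\in\OO(Q)$ with $\sup_Q|h|\le1$. Denote by $H$ and $\xi_i^N$ the objects obtained by truncating $h\circ\Phi$ and the $c_{il}$ modulo $t^{N+1}$. By remark \ref{r:21} there are $s$ and $C$, independent of $N$ and $h$, such that $H$ and the truncated $c_{il}$ are bounded by $C$ for $|b|\le\delta$ and $|t|\le\rho:=N^{-s}$. Since $\xi_i(h\circ\Phi)=0$ and $\xi_i$ preserves the ideal $(t^{N+1})$, we have
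\begin{equation}\label{eq:7}
\xi_i^N(H)\equiv0\pmod{t^{N+1}}\,.
\end{equation}

Given a point $(b,t)$, follow during one unit of time the trajectory through it of the field $-\sum_{i\le\kappa}b_i\,\xi_i^N$, where the factors $b_i$ are kept equal to their initial values. Along this trajectory $b'$ moves linearly to $0$, the displacement of $b''$ is at most $\kappa C|b|$, and $t$ is multiplied by a factor of modulus at most $\exp(\kappa C|b|)$. Hence there is a neighborhood $V$ of $0$, independent of $N$, such that the trajectories starting in $V\times\{|t|\le\rho/2\}$ stay in $\{|b|\le\delta/2\,,\ |t|<\rho\}$.

The end point $\psi(b,t)$ is holomorphic in $(b,t)$ and belongs to $(b'=0)$. Integrating (\ref{eq:7}) along the trajectories we obtain
\begin{equation}\label{eq:8}
H\equiv H\circ\psi\pmod{t^{N+1}}\,.
\end{equation}

\vskip.1in

{\it $3^{rd}$ step: the estimate.} Let $E_{N,L}$ be the space of all $h$ such that, for every $j\le N$, the Taylor polynomial of order $L$ of $b''\mapsto(h\circ\Phi)_j(0,b'')$ at the origin is zero. Since $k-\kappa\le n-2$, these are at most $(N+1)(L+1)^{n-2}$ linear conditions.

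If $h\in E_{N,L}$ and $\sup_Q|h|\le1$, the Schwarz lemma gives $|H(0,b'',t)|\le C\,2^{-L}$ for $|b''|\le\delta/2$ and $|t|\le\rho$. Hence $|H\circ\psi|\le C\,2^{-L}$ on $V\times\{|t|\le\rho/2\}$. By (\ref{eq:8}) and Cauchy's inequalities,
\[
|(h\circ\Phi)_j(b)|\le C\,2^{-L}\,(2N^s)^j\qquad\text{for }b\in V\,,\ j\le N\,.
\]
This implies (\ref{eq:6}) for a suitable $a$.
\end{proof}

\subsection{Construction of a plurisubharmonic function}\label{ss:42}
Let $\mathcal{P}$ be the set of plurisubharmonic functions on the polydisc $2Q\subset\C^n$ that are $\le\log2$ and whose mean value on the torus $|z_1|=\dots=|z_n|=1$ is $\ge-n\log2$. By monotone convergence, $\mathcal{P}$ is stable under countable convex combinations. No element of $\mathcal{P}$ is identically $-\infty$.

\begin{rem}\label{r:41}
If $h$ is a polynomial of degree $\le d$ with $\sup_Q|h|=1$, then $\frac1d\log|h|\in\mathcal{P}$. Indeed, $|h|\le2^d$ on $2Q$ by the Bernstein--Walsh inequality \cite{Kl}. By Mahler's inequality \cite{Mah}, the sum of the moduli of the coefficients of $h$, which is $\ge1$, is at most $2^{nd}$ times the exponential of the mean value of $\log|h|$ on the torus.
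\end{rem}

\begin{lemma}\label{l:42}
There is $\varphi\in\mathcal{P}$ such that $\varphi\circ\g\equiv-\infty$ near $t=0$ for every convergent normalized tangent arc $\g$.
\end{lemma}

\begin{proof}
Apply lemma \ref{l:41} to the families of lemma \ref{l:22}. Each set $\Sigma$ is a countable union of embedded polydiscs of smaller dimension, and the restrictions of $\Phi$ to them are again Gevrey tangent families. By induction on the dimension we obtain countably many pairs $(\Phi,V)$ satisfying (\ref{eq:6}), such that every normalized arc has the form $\Phi(b,\cdot)$ with $b\in V$. Since we can take convex combinations with positive weights, it suffices to find $\varphi$ for the convergent members of one such pair.

Given an integer $\lambda\ge2$, set
\[
N=\lambda^{2n}\,,\qquad L=\lambda N\,,\qquad d=2n\,\lambda^{2n-1}\,.
\]
The codimension of $E_{N,L}$ is at most $2^{n-1}\lambda^{2n^2-n-2}$. The polynomials of degree $\le d$ form a space of dimension at least $d^n/n!\ge2^n\lambda^{2n^2-n}$. Hence $E_{N,L}$ contains a polynomial $h_\lambda$ of degree $\le d$ with $\sup_Q|h_\lambda|=1$. By remark \ref{r:41}, $\varphi_\lambda=\frac1d\log|h_\lambda|$ belongs to $\mathcal{P}$.

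Let $\g=\Phi(b,\cdot)$, $b\in V$, be convergent. Choose $0<\epsilon\le1$ such that $\g$ is holomorphic on the disc $|t|\le\epsilon$ and maps it into $Q$. The $j$-th Taylor coefficient of $h_\lambda\circ\g$ has modulus at most $\epsilon^{-j}$, and for $j\le N$ it satisfies (\ref{eq:6}). Therefore, for $|t|\le\epsilon/2$,
\[
|h_\lambda(\g(t))|\le(N+1)\,2^{-\lambda N}\,\lambda^{2naN}+2^{-N}\,.
\]
For large $\lambda$ the right hand side is at most $2^{-N/2}$. Since $N/d=\lambda/2n$, we get
\[
\varphi_\lambda(\g(t))\le-\frac{\log2}{4n}\,\lambda\qquad\text{for }|t|\le\epsilon/2\,.
\]
The function $\varphi=\sum_{i\ge1}2^{-i}\,\varphi_{2^i}\in\mathcal{P}$ does not depend on $\g$, and $\varphi(\g(t))=-\infty$ for $|t|\le\epsilon/2$.
\end{proof}

\subsection{End of the proof}\label{ss:43}
Let $\g$ be any convergent tangent arc centered in $Q$, let $\mathcal{L}$ be its leaf, and let $\g_v$ be as in lemma \ref{l:21}. Each function $\varphi\circ\g_v$ is subharmonic or identically $-\infty$ on its disc. By lemma \ref{l:42} the second case holds. Thus $\varphi=-\infty$ on a non-empty open subset of $\mathcal{L}$.

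Cover $Q\setminus\Sing(\F)$ by countably many flow boxes $P_\alpha\times T_\alpha$, where $P_\alpha\subset\C^p$ and $T_\alpha\subset\C^q$ are polydiscs. Set
\[
T'_\alpha=\{y\in T_\alpha\,|\,\varphi\equiv-\infty\text{ on }P_\alpha\times\{y\}\}\,.
\]
This set is pluripolar in $T_\alpha$, because $\varphi(x,\cdot)\not\equiv-\infty$ for some $x\in P_\alpha$. If $\varphi=-\infty$ on a non-empty open subset of a plaque, the same holds on the whole plaque. Hence $\mathcal{L}$ contains a plaque $P_\alpha\times\{y\}$ with $y\in T'_\alpha$.

Now let $P\times T$ be any flow box of $\F$ in $M$. The saturation of $P_\alpha\times T'_\alpha$ meets it in a set $P\times T'$, where $T'$ is covered by the images of $T'_\alpha$ under countably many local holonomy maps. These maps are biholomorphic, so that $T'$ and $P\times T'$ are pluripolar.

Taking the union over $\alpha$, we see that the leaves of the tangent arcs centered in $Q$ form a pluripolar set. Since $Z$ is covered by countably many charts like $Q$, the set $\Sep(\F,Z)$ is pluripolar.
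\qed

\section{Proofs of theorem \ref{t:1} and of the corollaries}\label{s:5}

\subsection{Proof of theorem \ref{t:1}}\label{ss:51}
Assume (a). Let $\sigma\colon U_k\to U$ be admissible and let $E$ be a non-invariant component of its exceptional divisor $D$. Near a general point of $E$ the divisor $D$ is smooth, and $\F_k$ is regular and transverse to it. Choose there a holomorphic vector field $\xi$ tangent to $\F_k$ and transverse to $E$, and set
\[
\Phi(b,t)=\sigma\big(\exp(t\xi)(b)\big)\,,
\]
where $b$ varies in a small polydisc of $E$. Since $\sigma$ is a local isomorphism outside $D$, for small $t\ne0$ the map $\Phi$ is a local biholomorphism with values in $M\setminus\Sing(\F)$. Moreover, $\Phi(b,0)\in Z$. Hence $\Phi$ is a convergent tangent family of rank $n$, and (b) follows.

Clearly (b) implies (c). If (c) holds, theorem \ref{t:3} gives a tangent family of rank $n$, and then theorem \ref{t:2} gives (a).
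\qed

\subsection{Proof of corollary \ref{c:1}}
By symmetry it is enough to assume that $\F$ is dicritical along $\{0\}$ and to prove the same for $\F'$.

In case (a), let $f\colon U\to U'$ be a representative of the homeomorphism. Let $\Gamma$ be a separatrix of $\F$ through $0$. Represent it as an analytic curve in a small neighborhood $B$ of $0$, in such a way that $\Gamma\setminus\{0\}$ is contained in a leaf. Near each of its points $\Gamma\setminus\{0\}$ coincides with a plaque. The map $f$ sends a small piece of this plaque into a plaque of $\F'$, and the image is open in that plaque by invariance of domain. Thus $f(\Gamma)\setminus\{0\}$ is a closed analytic curve in $f(B)\setminus\{0\}$. By the Remmert--Stein theorem $f(\Gamma)$ is analytic, so that it is a separatrix of $\F'$. It follows that
\[
f\big(\Sep(\F|_U,\{0\})\big)\subset\Sep(\F'|_{U'},\{0\})\,.
\]
The left hand side has interior points, and we conclude by theorem \ref{t:1}.

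In case (b), let $f$ be a formal automorphism of $(\C^n,0)$ such that $f^*\om'$ is the product of $\om$ by a formal unit, where $\om$ and $\om'$ define $\F$ and $\F'$. Let $\Phi$ be the family of \S\ref{ss:51}. Since $\Phi_0=0$, the composition $f\circ\Phi$ is a well defined element of $\OO(\Delta)[[t]]^n$. It is a tangent family of rank $n$ for $\F'$, and theorem \ref{t:2} applies.
\qed

\subsection{Proof of corollary \ref{c:2}}
The vector field $\pa/\pa\tau+X$ defines a foliation by curves $\F$ on $\C\times\mathbb{P}^n$. Its singular set $Z$ is contained in the hypersurface at infinity $H$. An algebraic pole gives a germ of invariant curve that meets $H$ and is not contained in it. If $H$ is invariant, this curve must meet $H$ at a point of $Z$.

Assume that the set in the statement is not pluripolar. Then either $H$ is not invariant or, by theorem \ref{t:1}, $\F$ is dicritical along $Z$. In both cases there is a sequence of blow-ups $\sigma$, empty in the first case, such that $\sigma^{-1}(H)$ has a non-invariant component $E$.

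Near a general point of $E$ there are coordinates $(b,t)\in\C^n\times\C$ in which $\sigma^{-1}(H)=(t=0)$ and the plaques are given by $b=\text{constant}$. The function $\tau\circ\sigma$ is not constant on the plaques. After moving to a nearby point of $E$ and multiplying $t$ by a unit, we can write $\tau\circ\sigma=\tau_0(b)+t^e$. The map $z\circ\sigma$ is meromorphic, has poles only on $(t=0)$, and tends to infinity when $t\to0$. Finally, $\sigma$ is a local biholomorphism for $t\ne0$. This is a principal balance.
\qed

\end{document}
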